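\documentclass[amsmath,amssymb,prl,onecolumn]{revtex4}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}

\begin{document}
\title{Optimal Adaptive Tomography with a Limited Number of Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the accuracy of single-copy quantum state tomography depends on the number $k$ of adaptive rounds. For states of rank at most $r$ in dimension $d$, we give a protocol that uses $N$ copies and reaches infidelity $O[(dr^2/N)^{1-2^{-k}}]$. We prove that no protocol does better when $r\ge 8k$. All constants are universal. In particular, $\log_2\log_2 N$ rounds give the optimal infidelity $O(dr^2/N)$. The best earlier protocols needed logarithmically many rounds and lost logarithmic factors in accuracy. For fixed $d$ and $r$, worst-case $1/N$ scaling is possible if and only if $k\ge r$.
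\end{abstract}
\maketitle

Quantum state tomography turns measurements on $N$ copies of an unknown state $\rho$ into an estimate $\tau$. Its error is commonly quantified by the \emph{infidelity} $1-F$, where $F=(\Tr\sqrt{\sqrt\rho\,\tau\sqrt\rho})^2$. For nearly pure states, measurements fixed in advance give an infidelity of roughly $N^{-1/2}$. Kravtsov \emph{et al.}~\cite{Kravtsov} observed scaling close to $1/N$ for polarization qubits, using the adaptive Bayesian algorithm of Ref.~\cite{Huszar}. They also found that the settings can be held fixed over growing blocks of measurements without visible loss. What is the best accuracy in an arbitrary dimension, and how many blocks does it take?

For a qubit two blocks suffice~\cite{Bagan,Mahler}. Two-stage protocols for qudits reach $1/N$ when the state is held fixed as $N\to\infty$~\cite{Pereira,Xiao}. The best guarantees that hold uniformly over states of rank at most $r$ in dimension $d$ are due to Chen \emph{et al.}~\cite{CHLLS} and to Flammia and O'Donnell~\cite{FO}. They reach infidelity $\gamma$ with $O(dr^2\gamma^{-1}\log^2(r/\gamma))$ copies and logarithmically many rounds (see also Ref.~\cite{Afham}). Nayak and Zhou~\cite{NZ} showed that $\Omega(dr^2/\eta^2)$ copies are needed for sufficiently small trace-norm error $\eta$, however adaptive the single-copy protocol is. The case $r=d$ is also treated in Refs.~\cite{CHLLS,Keskin}. Since $\|\rho-\tau\|_1\le2\sqrt{1-F}$, this gives the lower bound $\Omega(dr^2/\gamma)$. Without adaptivity, $\Omega(dr^2/[\gamma^2\log(1/\gamma)])$ copies are needed~\cite{Haah}. To our knowledge, no lower bound specific to a given number $k\ge2$ of rounds was known.

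Here we remove the logarithmic gap, reduce the number of rounds exponentially, and find the trade-off between rounds and accuracy. The closest trade-off we know is that of Chen, Gong, Ye and Zhang~\cite{CGYZ}, for bosonic Gaussian states under Gaussian measurements. It has a similar doubly exponential form, and its lower bound is proved by a recursion for the Fisher information about one angle. We also use a Fisher-information recursion, but it has to cover arbitrary single-copy measurements and of order $dr$ parameters.

\paragraph{Tomography in rounds.}
A $k$-round protocol divides at most $N$ copies into $k$ blocks of prescribed sizes. Each copy is measured separately with an arbitrary POVM. The POVMs of a block may differ from copy to copy, and may depend on a random seed and on all outcomes of earlier blocks. Thus $k=1$ is non-adaptive tomography.

Let $d\ge2$ and $1\le r\le d$. The choice $r=d$ means that nothing is assumed about the state. Define $\gamma_k$ as the infimum of all $\gamma$ for which some $k$-round protocol achieves $1-F\le\gamma$ with probability at least $2/3$, for every $\rho$ of rank at most $r$. Put
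\[
\epsilon=dr^2/N .
\]
Below, $c$, $C$ and the constants implied by $O(\cdot)$ are universal and positive.

\begin{theorem}\label{upper}
For all $d,r,N,k$ we have $\gamma_k\le C\epsilon^{1-2^{-k}}$.
\end{theorem}

\begin{theorem}\label{lower}
If $r\ge8k$ and $\epsilon\le1$, then $\gamma_k\ge c\,\epsilon^{1-2^{-k}}$.
\end{theorem}

\begin{theorem}\label{small}
(a) If $k\ge r$, then $\gamma_k\le Cdr^4/N$.
(b) If $k<r$, then $\gamma_k\ge c_k(N\ln N)^{-(1-2^{-k})}$ for $N\ge N_k$, where $c_k>0$ and $N_k$ depend only on $k$.
\end{theorem}

For $\epsilon\le1/4$ and $k\ge\log_2\log_2(1/\epsilon)$ we have $\epsilon^{-2^{-k}}\le2$, so Theorem~\ref{upper} gives infidelity $O(\epsilon)$. Together with Ref.~\cite{NZ}, this shows that the copy complexity of single-copy tomography is $\Theta(dr^2/\gamma)$ for all sufficiently small $\gamma$. If $r\ge8\log_2\log_2(1/\epsilon)$, Theorem~\ref{lower} shows that infidelity $O(\epsilon)$ also requires $\log_2\log_2(1/\epsilon)-O(1)$ rounds.

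For fixed $d,r,k$ these results determine the scaling exponent in every case:
\begin{equation}
\lim_{N\to\infty}\frac{\ln(1/\gamma_k)}{\ln N}=
\begin{cases}1-2^{-k},&k<r,\\ 1,&k\ge r.\end{cases}
\end{equation}
For example, the best two-stage protocol for a qutrit has worst-case exponent $3/4$. This is consistent with fixed-state results~\cite{Pereira,Xiao}, because the hardest states depend on $N$.

\paragraph{The distance.}
We write $\|\cdot\|$ and $\|\cdot\|_2$ for the operator and Frobenius norms, and $\rho+\lambda$ for $\rho+\lambda I$. The Bures distance between positive semidefinite matrices is
\begin{equation}\label{bures}
B(A,A')=\min\{\|V-V'\|_2:\ VV^\dagger=A,\ V'V'^\dagger=A'\},
\end{equation}
where $V,V'$ may be rectangular. It is a metric, and $B^2=\Tr A+\Tr A'-2\Tr\sqrt{\sqrt A A'\sqrt A}$~\cite{Bhatia}. For states, $1-F\le B^2\le2(1-F)$.

For a positive definite $\sigma$ with eigenvalues $\sigma_a$, define
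\[
\chi_\sigma(D)=\sum_{a,b}\frac{|D_{ab}|^2}{\sigma_a+\sigma_b},
\]
with matrix elements taken in an eigenbasis of $\sigma$. The next lemma bounds the infidelity when $\sigma$ resolves the spectrum only down to a level $\lambda$.

\begin{lemma}\label{fid}
Let $\rho,\tau$ be states of rank at most $r$, let $\lambda>0$, and suppose $0<\sigma\le\frac32(\rho+\lambda)$ and $\sigma\le\frac32(\tau+\lambda)$. With $\chi=\chi_\sigma(\tau-\rho)$,
\[
1-F(\rho,\tau)\le\tfrac92\chi+3\sqrt{r\lambda\chi}.
\]
\end{lemma}

\begin{proof}
Let $a_i$ and $b_j$ be the eigenvalues of $\rho$ and $\tau$, and let $w_{ij}$ be the squared overlaps of their eigenvectors. The form $\chi_\sigma$ is the quadratic form of the inverse of the map $D\mapsto\sigma D+D\sigma$. This map is at most $3/2$ times the map $D\mapsto(\rho+\lambda)D+D(\tau+\lambda)$. Inversion reverses the order, so
\[
\chi':=\sum_{i,j}w_{ij}\frac{(a_i-b_j)^2}{a_i+b_j+2\lambda}\le\tfrac32\chi .
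\]
By Eq.~\eqref{bures}, $1-F\le\|\sqrt\rho-\sqrt\tau\|_2^2=\sum w_{ij}(\sqrt{a_i}-\sqrt{b_j})^2$.

For pairs with $a_i+b_j\ge\lambda$ we use $(\sqrt a-\sqrt b)^2\le(a-b)^2/(a+b)$. They contribute at most $3\chi'$. For pairs with $0<a_i+b_j<\lambda$ we use $(\sqrt a-\sqrt b)^2\le|a-b|$. Their weights $w_{ij}$ sum to at most $2r$, by the rank assumption. By the Cauchy--Schwarz inequality they contribute at most $\sqrt{2r\cdot3\lambda\,\chi'}$.
\end{proof}

\paragraph{Filtered measurements.}
Our basic measurement attenuates the state with a filter $0\le K\le I$ and then applies the uniform POVM. Its elements are $d\,K\proj uK\,du$, where $du$ is the uniform probability measure on unit vectors, together with the loss outcome $I-K^2$. We record the matrix $(d+1)\proj u-I$ for outcome $u$, and the zero matrix for a loss. Let $Y$ be the average of $n$ such records.

Related transformations were used experimentally in Ref.~\cite{Moiseevskiy}. Filtering repeatedly by the current estimate is analogous to recursive preconditioning~\cite{Kamath} and to adaptive unsqueezing~\cite{Bittel,CGYZ}. The following bound adapts the argument of Ref.~\cite{Guta}.

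\begin{lemma}\label{filter}
Let $p=\Tr K\rho K$ and $h>0$. With probability at least $1-e^{5d-h}$,
\[
\|Y-K\rho K\|\le8\sqrt{ph/n}+4h/n .
\]
\end{lemma}

\begin{proof}
The second-moment formula for the uniform measure gives $\E Y=K\rho K$. Fix a unit vector $z$, and let $\xi$ be the expectation value of one record in the state $z$. Diagonalizing $K\rho K$ and applying H\"older's inequality gives
\[
d\int\langle u|K\rho K|u\rangle\,|\langle z|u\rangle|^{2q}\,du\le pd\int|\langle z|u\rangle|^{2q+2}du\le\frac{p\,(q+1)!}{(d+1)^q}.
\]
Hence $\E|\xi|^q\le p[(q+1)!+1]\le p\,2^qq!$ for integers $q\ge2$. Bernstein's inequality (Theorem 2.10 of Ref.~\cite{BLM}, with variance parameter $8p$ per copy and scale parameter $2$) gives
\[
|\langle z|Y-K\rho K|z\rangle|\le4\sqrt{ph/n}+2h/n
\]
except with probability $2e^{-h}$. The unit sphere has a $1/4$-net of at most $9^{2d}$ points, and the norm of a Hermitian matrix is at most twice the largest modulus of its quadratic form on this net. A union bound and $2\cdot9^{2d}\le e^{5d}$ complete the proof.
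\end{proof}

\paragraph{The adaptive protocol.}
We now prove Theorem~\ref{upper}. Put $\beta=C_0\epsilon$, where $C_0$ is a large universal constant. We may assume $\beta\le1$, since otherwise the claim is trivial. We may also assume $k\le1/\beta$, since $k=\lfloor1/\beta\rfloor$ already gives $\beta^{1-2^{-k}}\le2\beta$. Choose the decreasing resolution levels
\begin{equation}\label{levels}
\lambda_j=\frac{2^{k-j}}{r}\,\beta^{1-2^{-j}}\quad(0\le j\le k),\qquad\text{so that}\qquad
\frac{\lambda_j^2}{\lambda_{j-1}}=\frac{2^{k-j-1}\beta}{r}.
\end{equation}
The protocol maintains matrices $\sigma^{(j)}$ such that $\sigma^{(j)}-\lambda_j$ is positive semidefinite of rank at most $r$, and
\begin{equation}\label{inv}
\sigma^{(j)}\le\tfrac32(\rho+\lambda_j),\qquad \Tr[(\sigma^{(j)})^{-1}\rho]\le2r .
\end{equation}
These conditions hold for $\sigma^{(0)}=\lambda_0I$.

In round $j$ we use the filter $K_j=\sqrt{\lambda_{j-1}}\,(\sigma^{(j-1)})^{-1/2}$ on
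\[
n_j=\lceil5000\,h_j\,r\lambda_{j-1}/\lambda_j^2\rceil,\qquad h_j=5d+k-j+3,
\]
copies. Suppose Eq.~\eqref{inv} holds for $j-1$. Then $p\le2r\lambda_{j-1}$, and Lemma~\ref{filter} gives
\begin{equation}\label{data}
\|Y_j-K_j\rho K_j\|\le(0.16+0.0008)\lambda_j\le\lambda_j/6
\end{equation}
except with probability $e^{-(k-j)-3}$. These probabilities sum to less than $1/6$.

For $j<k$, choose any state $\tau_j$ of rank at most $r$ that satisfies Eq.~\eqref{data} in place of $\rho$, and set $\sigma^{(j)}=\tau_j+\lambda_j$. Here and below, the protocol outputs an arbitrary state if no admissible choice exists. When Eq.~\eqref{data} holds, $\rho$ itself is admissible, and $\|K_j(\tau_j-\rho)K_j\|\le\lambda_j/3$. Therefore
\[
\pm(\tau_j-\rho)\le\frac{\lambda_j}{3\lambda_{j-1}}\sigma^{(j-1)}
\le\frac{\lambda_j}{2\lambda_{j-1}}(\rho+\lambda_{j-1})\le\frac{\rho+\lambda_j}{2}.
\]
Thus $\frac12(\rho+\lambda_j)\le\sigma^{(j)}\le\frac32(\rho+\lambda_j)$, which implies Eq.~\eqref{inv} for $j$.

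\paragraph{The last round.}
The filter discards too many copies to estimate the block of large eigenvalues accurately, so round $k$ includes a second measurement. Write $\sigma=\sigma^{(k-1)}$ and $\lambda=\lambda_{k-1}$. Let $e_1,\dots,e_d$ be an eigenbasis of $\sigma$, ordered so that $\sigma_a=\lambda$ for $a>r$. On $n'=\lceil48r^3/\beta\rceil$ further copies we measure the POVM with elements
\[
\frac1{8r}\proj{e_a+\varphi e_b},\qquad 1\le a,b\le r,\quad\varphi\in\{\pm1,\pm i\},
\]
completed by the projector onto the span of $e_{r+1},\dots,e_d$. Both measurements of round $k$ depend only on earlier rounds.

Let $f_{ab\varphi}$ be the observed frequencies and put $R_{ab}=2r\sum_\varphi\bar\varphi f_{ab\varphi}$. By Born's rule, $R_{ab}$ has mean $\rho_{ab}$ and variance at most $2r(\rho_{aa}+\rho_{bb})/n'$. Let $\chi^{\rm top}$ be the part of the sum $\chi_\sigma$ with $a,b\le r$. By Eq.~\eqref{inv},
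\[
\E\chi^{\rm top}(R-\rho)\le\frac{2r}{n'}\sum_{a,b\le r}\Big(\frac{\rho_{aa}}{\sigma_a}+\frac{\rho_{bb}}{\sigma_b}\Big)\le\frac{8r^3}{n'}\le\frac\beta6 .
\]
So $\chi^{\rm top}(R-\rho)\le\beta$ except with probability $1/6$.

The output is any state $\tau$ of rank at most $r$ with
\[
\|Y_k-K_k\tau K_k\|\le\lambda_k/6,\qquad\chi^{\rm top}(R-\tau)\le\beta,\qquad\sigma\le\tfrac32(\tau+\lambda).
\]
With probability at least $2/3$, all the bounds above hold and $\rho$ is admissible. Then $D=\tau-\rho$ has rank at most $2r$ and satisfies $\chi^{\rm top}(D)\le4\beta$ and $\|\sigma^{-1/2}D\sigma^{-1/2}\|\le\lambda_k/(3\lambda)$. If $a>r$ or $b>r$, then $1/(\sigma_a+\sigma_b)\le\lambda/(\sigma_a\sigma_b)$. Consequently
\[
\chi_\sigma(D)\le4\beta+\lambda\|\sigma^{-1/2}D\sigma^{-1/2}\|_2^2\le4\beta+\frac{2r\lambda_k^2}{9\lambda}\le5\beta .
\]
Since $r\lambda\beta=2\beta^{2-2^{1-k}}$, Lemma~\ref{fid} gives $1-F\le32\,\beta^{1-2^{-k}}$.

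By Eq.~\eqref{levels}, the total number of copies is at most
\[
k+1+\frac{48r^3}{\beta}+\frac{10^4r^2}{\beta}\sum_{i\ge0}2^{-i}(5d+i+3)=O(dr^2/\beta).
\]
This is at most $N$ when $C_0$ is large enough, which proves Theorem~\ref{upper}. The costs of the rounds form a convergent series, and this is why no logarithm appears.

\paragraph{The prior.}
We turn to Theorem~\ref{lower}. We draw the state from a prior with $k+1$ layers of decreasing weight, chosen so that each layer hides the next one until it has itself been learned. For $l=0,\dots,k$ let
\[
m_l=1+\lceil2^{l-k}r/16\rceil,\qquad M_l=2m_l .
\]
Using $r\ge8k$, we have
\begin{equation}\label{ranks}
M_l\ge4,\qquad M_l\le2M_{l-1},\qquad M_k\ge r/8,\qquad 1+\sum_lm_l\le2k+3+\frac r8\le\frac{3r}4 .
\end{equation}
Let $G_l$ be independent complex $d\times m_l$ matrices whose entries have independent standard normal real and imaginary parts. For a fixed unit vector $|0\rangle$, set
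\[
\rho=\frac WZ,\qquad W=\proj0+\sum_{l=0}^ks_lG_lG_l^\dagger,\qquad Z=\Tr W\ge1,\qquad s_l=\frac{y_lM_l}{N}.
\]
This state has rank at most $r$. The weights $y_l$ are defined by
\begin{equation}\label{weights}
y_l=\tfrac1{300}(300/\epsilon)^{2^{-l}},\qquad\text{so that}\qquad y_0=1/\epsilon,\quad y_{l-1}=300\,y_l^2 .
\end{equation}
If this formula gives $y_k<1$, we instead take $y_k=1/4$ and $y_l=0$ for $l<k$, and call this the \emph{single-layer case}. In both cases $y_l\le1/\epsilon$ for all $l$, and
\begin{equation}\label{norm}
y_k\ge\frac{\epsilon^{-2^{-k}}}{1200},\qquad \E Z=1+\frac dN\sum_ly_lM_l^2\le1+\frac94<4 .
\end{equation}

\paragraph{The posterior.}
Refining a POVM can only help the protocol. We may therefore assume that each POVM has elements $w_v\proj v$ with unit vectors $v$. For continuous outcomes, sums over $v$ are read as integrals.

Let $\mathcal D_j$ consist of the seed and the outcomes of the first $j$ rounds, and let $\mathcal L_j$ be its likelihood as a function of $G_0,\dots,G_k$. Define
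\[
S_{j,l}=\nabla_{G_l}\ln\mathcal L_j,\qquad u_{j,l}=\frac{\E\|S_{j,l}\|_2^2}{dM_l},\qquad X_l(v)=\|G_l^\dagger v\|^2 .
\]
Gradients refer to the real inner product $\operatorname{Re}\Tr A^\dagger A'$, and $\E$ averages over both the prior and the data. Thus $u_{j,l}$ is the mean Fisher information per real parameter of layer $l$, and $u_{0,l}=0$.

To see beneath layer $l$, the protocol needs directions $v$ with small $X_l(v)$. The next lemma shows that it cannot find many of them while $u_{j,l}$ is bounded. The proof uses the integration by parts that underlies Hardy's inequality and the van Trees inequality~\cite{GillLevit}.

\begin{lemma}\label{hardy}
Let the weights $w_v\ge0$ and unit vectors $v$ satisfy $\sum_vw_v\proj v\le I$. Let $a_v>0$ and $s>0$. Suppose that $w_v$, $v$ and $a_v$ depend only on $\mathcal D_j$ and on the layers other than $l$, and that $s$ is a constant. Then
\begin{align}
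\E\sum_v\frac{w_v}{X_l(v)}&\le\frac{4d}{M_l}(1+u_{j,l}),\label{H1}\\
\E\sum_v\frac{w_vs^2X_l(v)}{a_v+sX_l(v)}&\le2M_ls^2\,\E\sum_v\frac{w_v}{a_v}+\frac{sd}{8}\,u_{j,l}.\label{H2}
\end{align}
\end{lemma}

\begin{proof}
Write $M=M_l$. Condition on $\mathcal D_j$ and on the other layers, fix $v$, and condition further on $(I-\proj v)G_l$. Denote the resulting expectation by $\langle\cdot\rangle$. The vector $x=G_l^\dagger v\in\mathbb R^M$ has a density $g\propto\mathcal L_j$ with respect to the standard Gaussian measure, and $\nabla_x\ln g=S_{j,l}^\dagger v$. Put $\iota_v=\langle\|S_{j,l}^\dagger v\|^2\rangle$. Removing the conditioning gives
\begin{equation}\label{budget}
\E\sum_vw_v\iota_v\le\E\|S_{j,l}\|_2^2=dMu_{j,l}.
\end{equation}

Because $Z\ge1$, the function $g$ is smooth and bounded and has bounded gradient. Integration by parts therefore gives $\langle\operatorname{div}\Phi\rangle=\langle\Phi\cdot x\rangle-\langle\Phi\cdot\nabla\ln g\rangle$ for $\Phi=x$ and for $\Phi=x/|x|^2$. The singularity at the origin produces no boundary term, since $M\ge4$. With the Cauchy--Schwarz inequality we obtain
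\[
\langle|x|^2\rangle\le M+\sqrt{\iota_v\langle|x|^2\rangle},\qquad
(M-2)\langle|x|^{-2}\rangle\le1+\sqrt{\iota_v\langle|x|^{-2}\rangle}.
\]
The inequality of arithmetic and geometric means, together with $M-2\ge M/2$, turns these into
\begin{equation}\label{moments}
\langle|x|^2\rangle\le2M+\iota_v,\qquad\langle|x|^{-2}\rangle\le\frac4M+\frac{4\iota_v}{M^2}.
\end{equation}
The second bound, Eq.~\eqref{budget} and $\sum_vw_v\le d$ give Eq.~\eqref{H1}.

The function $f(X)=s^2X/(a_v+sX)$ is increasing and concave. It satisfies $f(2M)\le2Ms^2/a_v$ and $f'(2M)=s^2a_v/(a_v+2sM)^2\le s/(8M)$. Bounding $f$ by its tangent at $2M$ and using the first bound in Eq.~\eqref{moments}, we get
\[
\langle f(|x|^2)\rangle\le\frac{2Ms^2}{a_v}+\frac{s\iota_v}{8M}.
\]
Summing over $v$ and using Eq.~\eqref{budget} gives Eq.~\eqref{H2}.
\end{proof}

\paragraph{Information gain per round.}
We claim that $u_{k,k}\le1$. Each measured copy adds to the score $S_{j,l}$ the term $\nabla_{G_l}\ln\langle v|W|v\rangle-\nabla_{G_l}\ln Z$. Given the state and all earlier outcomes, this term has mean zero. The second moments of the terms therefore add, and each is at most the second moment of $\nabla_{G_l}\ln\langle v|W|v\rangle$. Since $\|\nabla_{G_l}\langle v|W|v\rangle\|_2^2=4s_l^2X_l(v)$, one copy increases $\E\|S_{j,l}\|_2^2$ by at most
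\begin{equation}\label{onecopy}
4\,\E\sum_v\frac{w_vs_l^2X_l(v)}{Z\langle v|W|v\rangle}.
\end{equation}
This is at most $4s_ld$. In the single-layer case it follows that $u_{k,k}\le4y_k=1$.

Otherwise $y_l\ge1$ for all $l$. Consider a copy measured in round $j\le l$. The denominator in Eq.~\eqref{onecopy} is at least $s_{j-1}X_{j-1}(v)+s_lX_l(v)$, and the POVM depends only on $\mathcal D_{j-1}$. Apply Eq.~\eqref{H2} to layer $l$, with $s=s_l$ and $a_v=s_{j-1}X_{j-1}(v)$, which is almost surely positive. Then apply Eq.~\eqref{H1} to layer $j-1$. The contribution of the copy is at most
\[
\frac{32\,dM_ls_l^2}{s_{j-1}M_{j-1}}(1+u_{j-1,j-1})+\frac{s_ld}{2}\,u_{j-1,l}.
\]
A round contains at most $N$ copies, so
\begin{equation}\label{recursion}
u_{j,l}\le\Big(1+\frac{y_l}2\Big)u_{j-1,l}+32\,\frac{y_l^2M_l^2}{y_{j-1}M_{j-1}^2}\,(1+u_{j-1,j-1}),\qquad1\le j\le l .
\end{equation}

We now show $u_{l,l}\le1$ by induction on $l$, starting from $u_{0,0}=0$. Put $i=l-j$. Equation~\eqref{weights} and the monotonicity of $y_l$ give $y_{j-1}\ge300^{\,i+1}y_l^{\,i+2}$. Equation~\eqref{ranks} gives $M_l\le2^{i+1}M_{j-1}$. Also $1+y_l/2\le2y_l$. Iterating Eq.~\eqref{recursion} from $u_{0,l}=0$, we find
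\[
u_{l,l}\le64\sum_{i\ge0}\frac{(2y_l)^i\,4^{i+1}\,y_l^2}{300^{\,i+1}y_l^{\,i+2}}=\frac{256}{292}<1 .
\]
This proves the claim.

\paragraph{Residual infidelity.}
Let $\tau$ be the output of the protocol. Let $\Pi$ project onto the orthogonal complement of $|0\rangle$ and the ranges of $G_0,\dots,G_{k-1}$. Obtain $\Pi'$ from $\Pi$ by removing $m_k$ leading eigenvectors of $\Pi\tau\Pi$ in the range of $\Pi$. Then $\Pi'$ depends only on $\mathcal D_k$ and on the layers below $k$, and its rank is at least $d/4$ by Eq.~\eqref{ranks}.

Take optimal factors $\rho=VV^\dagger$ and $\tau=V'V'^\dagger$ in Eq.~\eqref{bures}, and write $B=B(\rho,\tau)$. The matrix $\Pi V$ has rank at most $m_k$. The Eckart--Young theorem gives $\|\Pi'V'\|_2\le\|\Pi V'-\Pi V\|_2\le B$, and hence $\|\Pi'V\|_2\le2B$. Therefore
\[
1-F\ge\frac{B^2}2\ge\frac{\Tr\Pi'\rho}{8}=\frac{s_k}{8Z}\sum_iX_k(v_i),
\]
where $\{v_i\}$ is an orthonormal basis of the range of $\Pi'$.

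Equation~\eqref{H1} and $u_{k,k}\le1$ give $\E\sum_i1/X_k(v_i)\le8d/M_k$. By Markov's inequality and Eq.~\eqref{norm}, with probability at least $1/2$ we have both $\sum_i1/X_k(v_i)\le32d/M_k$ and $Z\le16$. On this event the Cauchy--Schwarz inequality gives $\sum_iX_k(v_i)\ge dM_k/512$, so
\[
1-F\ge2^{-16}\,\frac{y_kdM_k^2}{N}\ge2^{-22}y_k\epsilon\ge\frac{2^{-22}}{1200}\,\epsilon^{1-2^{-k}} .
\]
No protocol can thus guarantee a smaller infidelity with probability $2/3$ for every state in the support of the prior. This proves Theorem~\ref{lower}.

\paragraph{States of small rank.}
For Theorem~\ref{small}(a) we project out eigenvectors, as in Refs.~\cite{CHLLS,FO}, but remove exactly one per round. Assume $N\ge r$, since otherwise the claim is trivial. Put $n=\lfloor N/r\rfloor$ and $\nu=384rd/n=O(\epsilon)$.

Start with $Q_1=I$. In round $j\le r$, measure $n$ copies with the filter $Q_j$. Let $\mu_j$ and $e_j$ be the largest eigenvalue and a corresponding unit eigenvector of $Y_j$ compressed to the range of $Q_j$. Set $Q_{j+1}=Q_j-\proj{e_j}$. The output is $T/\Tr T$, where $T=\sum_j\mu_j^+\proj{e_j}$ and $\mu^+=\max(\mu,0)$.

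For the analysis define
\[
\rho_j=Q_j\rho Q_j,\qquad a_j=\|\rho_j\|,\qquad\alpha_j=\langle e_j|\rho|e_j\rangle,\qquad b_j=Q_{j+1}\rho e_j .
\]
Apply Lemma~\ref{filter} with $h=6d$ and $p\le ra_j$. Except with total probability $re^{-d}<1/3$, each $Y_j$ is within $\delta_j=\sqrt{a_j\nu}+\nu$ of $\rho_j$ in operator norm. Then $|\alpha_j-\mu_j|$, $|a_j-\mu_j|$ and $\|b_j\|$ are all at most $\delta_j$. We claim that
\begin{equation}\label{peel}
\|b_j\|^2/\alpha_j\le25\nu,\qquad\Big(\sqrt{\alpha_j}-\sqrt{\mu_j^+}\Big)^2\le25\nu ,
\end{equation}
where $b_j/\sqrt{\alpha_j}$ is read as zero if $\alpha_j=0$. If $a_j\ge25\nu$, then $\alpha_j\ge a_j-2\delta_j\ge a_j/2$, and both quantities are at most $\delta_j^2/\alpha_j\le3\nu$. If $a_j<25\nu$, the second quantity is at most $\delta_j\le6\nu$. The first is at most $a_j$, because the Schur complement $A_j=\rho_{j+1}-b_jb_j^\dagger/\alpha_j$ is positive semidefinite.

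The matrices $\rho_j$ and $\alpha_j\proj{e_j}+\rho_{j+1}$ have the respective factors
\[
\big(\sqrt{\alpha_j}e_j+b_j/\sqrt{\alpha_j},\ 0,\ \sqrt{A_j}\big),\qquad
\big(\sqrt{\alpha_j}e_j,\ b_j/\sqrt{\alpha_j},\ \sqrt{A_j}\big).
\]
Their Bures distance is therefore at most $\sqrt{50\nu}$. Adding the same positive matrix to both arguments does not increase $B$. By the triangle inequality, $\Omega=\sum_j\alpha_j\proj{e_j}+\rho_{r+1}$ satisfies $B^2(\rho,\Omega)\le50r^2\nu$.

It remains to bound $\Tr\rho_{r+1}$. If some $a_j<25\nu$, then $\Tr\rho_{r+1}\le25r\nu$. Otherwise $\alpha_j\ge\|\rho_{r+1}\|/2$ for every $j$, so the eigenvalues of $\Omega$ beyond the largest $r$ sum to at least $\frac12\Tr\rho_{r+1}$. Since $\rho$ has rank at most $r$, the Eckart--Young theorem bounds this sum by $B^2(\rho,\Omega)$. In both cases $\Tr\rho_{r+1}\le100r^2\nu$.

With Eq.~\eqref{peel} we get $B^2(\Omega,T)\le125r^2\nu$, and hence $B^2(\rho,T)=O(dr^4/N)$. Finally, writing $t=\Tr T$ and $F=F(\rho,T/t)$, we have $B^2(\rho,T)=1+t-2\sqrt{tF}\ge1-F$. If $T=0$, then $B^2(\rho,T)=1$ and any output meets the bound. This proves part (a).

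For Theorem~\ref{small}(b) we use layers of rank one in a fixed subspace of dimension $k+1\le r$. Let $\psi_0,\dots,\psi_{k-1}$ be independent uniformly random unit vectors in this subspace, and let $\psi_k$ be a unit vector in it orthogonal to all of them. For a small universal constant $c'$ put
\[
\beta=\frac{c'}{k^2N\ln N},\qquad t_l=\beta^{1-2^{-l}},\qquad
\omega_0=\proj{\psi_0},\qquad\omega_l=(1-t_l)\omega_{l-1}+t_l\proj{\psi_l}.
\]
Then $t_l^2/t_{l-1}=\beta$, and $t_l\le t_{l-1}/4$ for $1\le l\le k$ once $N$ is large.

We compare the experiment on $\rho\in\{\omega_{k-1},\omega_k\}$ with a reference experiment in which round $j$ receives copies of $\omega_{j-1}$. In the reference experiment, the POVMs of round $j$ are independent of $\psi_{j-1}$. We restrict all POVMs to the subspace and refine them to rank one, so that $\sum_vw_v=k+1$.

For each $j\le k$ we can write $\rho=(1-q)\omega_{j-1}+q\omega'$ with a state $\omega'$ and $q\le2t_j\le1/2$. Put $a=\langle v|\omega_{j-1}|v\rangle$, $b=\langle v|\omega'|v\rangle$ and $X=|\langle v|\psi_{j-1}\rangle|^2$, so that $a\ge t_{j-1}X$. The outcome $v$ contributes to the $\chi^2$ divergence between the two single-copy distributions an amount $w_v$ times
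\[
\frac{q^2(a-b)^2}{(1-q)a+qb}\le2q^2+\min\Big(\frac{2q^2}a,\,q\Big)\le8\beta+\min\Big(\frac{8\beta}X,\,1\Big).
\]
In the reference experiment $X$ has density $k(1-X)^{k-1}\le k$ on $[0,1]$. The right-hand side therefore has mean $O(k\beta\ln(1/\beta))$.

Relative entropy is bounded by the $\chi^2$ divergence. By the chain rule, the relative entropy of the reference law of $(\psi_0,\dots,\psi_k,\mathcal D_k)$ with respect to either true law is $O(k^2N\beta\ln(1/\beta))$. This is at most $1/50$ for small $c'$ and large $N$. By Pinsker's inequality, both total variation distances are at most $1/10$.

Since $F(\omega_{k-1},\omega_k)=1-t_k$, we have $B^2(\omega_{k-1},\omega_k)\ge t_k$. No estimate can have infidelity below $t_k/8$ with both states. One of these two success events thus has reference probability at most $1/2$, and true probability at most $3/5$. Hence $\gamma_k\ge t_k/8$, which proves part (b).

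\paragraph{Conclusion.}
The quadratic advantage of adaptive tomography observed for qubits extends to every dimension, with the optimal prefactor $dr^2$ and no logarithmic loss. It is acquired gradually: each round halves the distance of the worst-case exponent from $1$, until the number of rounds reaches the rank. The optimum is reached after at most about $\log_2\log_2N$ rounds.

Some questions remain. For $k<r<8k$ we have determined the exponent of $N$, but not the logarithmic corrections or the dependence on $d$ and $r$. The factor $r^4$ in Theorem~\ref{small}(a) may not be optimal. We assumed ideal measurements, and did not optimize constants or classical running time. The lower bounds apply to every choice rule, including the entropy-based Bayesian rule of Refs.~\cite{Kravtsov,Huszar} when it is run in $k$ blocks. Whether that rule attains them is open.

\end{document}
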